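\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,paralist,mathptmx}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\link}{\operatorname{link}}
\newcommand{\st}{\operatorname{star}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title{Discrete Morse Theory and the Number of Smooth Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine, up to an exponential factor and in every dimension $d\ge 3$, how many simplicial complexes with at most $N$ facets occur as smooth triangulations of closed $d$-manifolds. A triangulation can be rebuilt from its vertex links and the critical edges of a discrete Morse function, and the number of critical edges is controlled by face numbers. We obtain the following.
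\begin{compactenum}[\rm(1)]
\item There are $N^{N/((d-1)(d+2))}e^{O(N)}$ smooth triangulations.
\item For $d\ge4$, almost all of them have first Betti number asymptotic to $N/((d-1)(d+2))$.
\item A fixed $d$-manifold has at most $N^{2N/((d-2)(d+1)(d+2))}e^{O(N)}$ smooth triangulations.

(This bears on a question of Gromov, which we do not settle.)
\item The exponent in (1) is valid for arbitrary triangulations in all dimensions if and only if spheres of all dimensions have $N^{o(N)}$ triangulations.

(Both statements are equivalent to a conjecture of Chapuy and Perarnau.)
\end{compactenum}
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Discrete quantum gravity replaces an integral over Riemannian metrics by a sum over triangulations, each weighted exponentially in its number $N$ of facets \cite{ADJ}. Whether such a sum converges, and which triangulations dominate it, are counting problems. For surfaces they are well understood: the $2$-sphere has exponentially many triangulations \cite{Tutte}, and the superexponential growth of the total count is due to the genus.

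In higher dimensions there are two basic questions. How many triangulated $d$-manifolds are there altogether? And how many triangulations does a single manifold have? Gromov \cite{Gromov} asked whether the second number is at most exponential in $N$; see \cite{DP} for a recent account.

Exponential bounds are known for several restricted classes. Durhuus and Jonsson \cite{DJ} and Benedetti and Ziegler \cite{BZ} obtained one for locally constructible (LC) manifolds, which include the shellable spheres. Benedetti \cite{Ben} extended it to manifolds having a discrete Morse function with a bounded number of critical $(d-1)$-cells. In his estimate each such cell contributes a factor of order $N$. Benedetti and Pavelka \cite{BP} weakened the LC condition in another direction, and Adiprasito and Benedetti \cite{AB} proved that spheres have exponentially many geometric triangulations.

Less is known about the total count. The closest earlier work is by Chapuy and Perarnau \cite{CP}. They count \emph{coloured} triangulations, which need not be simplicial complexes. Their number grows like $N^{\alpha_dN}$, where $\alpha_3=\frac16$, $\;\frac18\le\alpha_4\le\frac13$, and
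\[
\frac1{2d}\ \le\ \alpha_d\ \le\ \frac16+\frac{3(d-3)}{20}\qquad(d\ge5).
\]
They conjectured that $\alpha_d\to0$. We know of no earlier matching bounds in any dimension $d\ge4$.

Here we give matching bounds in all dimensions for \emph{smooth} triangulations, the ones that Whitehead \cite{WhC1} showed to exist on every smooth manifold. No restriction is placed on topology, curvature or vertex degrees. Throughout the paper,
\[
\gamma_d:=(d-1)(d+2).
\]

\begin{mainthm}[Theorem \ref{thm:count}]\label{main1}
For each $d\ge3$, the number of combinatorial types of smooth triangulations of closed connected $d$-manifolds with at most $N$ facets is $N^{N/\gamma_d}\,e^{O(N)}$.
\end{mainthm}

In dimension four the exponent is $\frac1{18}$. The same formula counts the manifolds whose vertex links are all shellable, or all LC. We can also say which topologies dominate.

\begin{mainthm}[Theorem \ref{thm:typical}]\label{main2}
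Let $d\ge4$ and let $N$ be large. All but a fraction $e^{-N}$ of the triangulations in Main Theorem~\ref{main1} have $O(N/\log N)$ vertices and first Betti number $N/\gamma_d+O(N/\log N)$.
\end{mainthm}

When the topology is fixed, the exponent drops from order $d^{-2}$ to order at most $d^{-3}$.

\begin{mainthm}[Theorem \ref{thm:fixed}]\label{main3}
For every closed connected smooth manifold $X$ of dimension $d\ge3$ there is a constant $C$ such that $X$ has at most
$C^N\,N^{2N/((d-2)(d+1)(d+2))}$
smooth triangulations with at most $N$ facets.
\end{mainthm}

For example, the $4$-sphere has at most $C^NN^{N/30}$ smooth triangulations. This falls short of the exponential bound Gromov asked for, and even of the subfactorial bound $N^{o(N)}$. Our last result shows that the subfactorial bound is exactly what is needed to remove the word ``smooth'' from Main Theorem~\ref{main1}.

\begin{mainthm}[Theorem \ref{thm:equiv}]\label{main4}
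The following are equivalent.
\begin{compactenum}[\rm(i)]
\item For every $d$, the $d$-sphere has $N^{o(N)}$ triangulations with at most $N$ facets.
\item For every $d\ge3$, there are $N^{N/\gamma_d+o(N)}$ triangulated $d$-manifolds with at most $N$ facets.
\item $\alpha_d=\frac1{2d}$ for every $d\ge3$.
\item $\alpha_d\to0$, as conjectured by Chapuy and Perarnau.
\end{compactenum}
\end{mainthm}

Several ideas in the proofs come from elsewhere. Paying a factor $N$ for each critical cell is the idea of \cite{Ben}. We use critical edges instead of critical $(d-1)$-cells, and describe the vertex links separately, using \cite{AB}. Averaging over vertex orderings is due to Bagchi and Datta \cite{BD} and Murai \cite{Murai}; Murai and Novik \cite{MN} used it to bound the rank of the fundamental group. Our extremal examples are stacked manifolds in the sense of Walkup \cite{Walkup}. Like the coloured examples of \cite{CP}, they are built from permutations, but they must also be made simplicial and smooth.

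\section{Background}

All simplicial complexes are finite and are counted up to isomorphism. Implied constants may depend on the dimension. We write $f_i$ for the number of $i$-faces and $b_1$ for the first Betti number over $\RR$.

\subsection{Manifolds and smooth triangulations}

A \emph{$d$-manifold} is a simplicial complex homeomorphic to a closed connected topological $d$-manifold. The link of each non-empty face is a homology manifold with the homology of a sphere. A \emph{normal pseudomanifold} is a connected pure complex in which every ridge lies in exactly two facets and every face of codimension at least two has connected link. Manifolds and their links of positive dimension are normal pseudomanifolds. Any two facets of a normal pseudomanifold are joined by a sequence of facets in which consecutive ones share a ridge.

A $d$-manifold $M$ is a \emph{smooth triangulation} of a smooth manifold $X$ if there is a homeomorphism $t:|M|\to X$ that is smooth on each simplex and whose differential at each point $x$ is injective on the tangent cone of $|M|$ at $x$ \cite[\S8]{Munkres}. If $x$ is a vertex, the differential sends this cone onto a complete simplicial fan in $T_{t(x)}X$, by invariance of domain. So each vertex link is isomorphic to a \emph{geometric} triangulation of $S^{d-1}$, that is, a triangulation by spherical simplices.

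\begin{thm}[Adiprasito--Benedetti \cite{AB}]\label{thm:AB}
For each $e\ge2$ there is a constant $C$ such that at most $C^m$ combinatorial types of geometric triangulations of $S^e$ have $m$ facets.
\end{thm}

The same bound holds for LC spheres, and hence for shellable spheres \cite{BZ}.

A \emph{tree of $d$-simplices} is obtained from a $d$-simplex by repeatedly attaching a cone over a boundary $(d-1)$-face. Its boundary is a \emph{stacked sphere}, and is shellable. By induction, a tree of $d$-simplices is the clique complex of its graph, and all its faces of dimension at most $d-2$ lie on its boundary. Hence for $d\ge3$ it is determined by its boundary.

\subsection{Face numbers}

For a $d$-dimensional complex $K$ put
\[
g_2(K)=f_1-(d+1)f_0+\tbinom{d+2}2,\qquad \rho(K)=g_2(K)\big/\tbinom{d+2}2 .
\]
The $h$-vector $(h_0,\dots,h_{d+1})$ satisfies $\sum h_j=f_d$, $\;h_1=f_0-d-1$ and $h_2=g_2+h_1$.

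\begin{thm}[Lower Bound Theorem \cite{Barnette,Kalai,Fog,Tay}]\label{thm:LBT}
Let $K$ be a normal pseudomanifold of dimension $e\ge2$. Then $f_e\ge ef_0-(e+2)(e-1)$, and the graph of $K$ is generically infinitesimally rigid in $\RR^{e+1}$.
\end{thm}

Fix an ordering of the vertices of $K$. The \emph{lower link} of $v$ is the subcomplex of $\link v$ induced by the vertices that precede $v$. Let $\mu_0$ be the number of vertices whose lower link is empty. Let $\mu_1$ be the sum, over the other vertices, of the number of components of the lower link minus one.

\begin{thm}[Murai \cite{Murai}; see {\cite[Theorem 1.2]{MN}}]\label{thm:Murai}
If $K$ is a normal pseudomanifold of dimension $d\ge3$, the average of $\mu_1-\mu_0+1$ over all vertex orderings is at most $\rho(K)$.
\end{thm}

The next result is used only for Main Theorem~\ref{main3}. It combines the description of the Gorenstein quotient of a face ring in \cite{NS} with the Lefschetz theorem in characteristic two \cite{APP,KX}.

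\begin{thm}[Manifold $g$-theorem]\label{thm:g}
For a $d$-manifold $M$ there are integers $c_0,\dots,c_{d+1}$, depending only on $d$ and on the mod $2$ Betti numbers of $M$, such that the sequence $h''_j=h_j+c_j$ $(0\le j\le d+1)$ is non-negative, symmetric and unimodal.
\end{thm}

\subsection{Coloured triangulations}

A \emph{$(d+1)$-coloured graph} $G$ is a bipartite $(d+1)$-regular multigraph whose edges are properly coloured by $1,\dots,d+1$. Take a $d$-simplex with vertices coloured $1,\dots,d+1$ for each node. For each edge of colour $i$, glue the two simplices along the facets opposite to colour $i$, preserving colours. This gives a cell complex $X(G)$. Its faces with colour set $J$ correspond to the components of the graph $G-J$ obtained by deleting the edges with colours in $J$.

Following \cite{CP}, let $M_d(N)$ be the number of such graphs on $N$ labelled nodes for which $X(G)$ is a topological manifold, and put
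\[
\alpha_d=\limsup_{N\to\infty}\frac{\log (M_d(N)/N!)}{N\log N}.
\]
A connected coloured graph has at most $N$ automorphisms, and components can be counted separately. So $\alpha_d$ is also the exponent for connected unlabelled graphs.

\section{Main results}

\subsection{Critical edges}

In this section we bound the number of critical edges of a manifold by its number of facets (\textbf{Corollary~\ref{cor:morse}}).

\begin{definition}
A set $A$ of edges of a $d$-manifold $M$ \emph{percolates} if all edges of $M$ can be obtained from $A$ by repeatedly adding the third edge of a triangle of $M$ whose other two edges are already present. Such a set is a connected spanning subgraph. We write $r(M)$ for the minimum of $|A|-f_0(M)+1$ over all percolating sets $A$.
\end{definition}

The cycles of a percolating set generate $H_1(M)$, so $b_1(M)\le r(M)$.

\begin{remark}
The number $r(M)$ is the least number of critical edges of a discrete Morse function \cite{Forman} with one critical vertex. Given $A$, match a spanning tree of $A$ with all vertices but one, and match each edge outside $A$ with the triangle that produced it. Conversely, for any such Morse function the edges not matched with triangles percolate.
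\end{remark}

\begin{lemma}\label{lem:rrho}
For every $d$-manifold $M$ with $d\ge3$ we have $r(M)\le\rho(M)$.
\end{lemma}

\begin{proof}
Fix a vertex ordering. For each vertex $v$ and each component of its lower link, put in $A$ one edge from $v$ to that component. Then $|A|=\mu_1+f_0-\mu_0$.

We claim that $A$ percolates. Suppose inductively that all edges between vertices preceding $v$ have been obtained. If $vu$ has been obtained and $uw$ is an edge of the lower link of $v$, then the triangle $vuw$ produces $vw$. Hence all edges from $v$ to earlier vertices are obtained.

So $r(M)\le\mu_1-\mu_0+1$ for every ordering, and Theorem~\ref{thm:Murai} applies.
\end{proof}

Let $K$ be a normal pseudomanifold of dimension $d\ge3$. For a vertex $v$ define
\[
\delta_v=f_{d-1}(\link v)-(d-1)f_0(\link v)+(d+1)(d-2).
\]
By Theorem~\ref{thm:LBT}, $\delta_v\ge0$. The next identity is the usual reduction to vertex links in the proof of that theorem.

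\begin{lemma}\label{lem:facets}
$\displaystyle f_d(K)=d\,f_0(K)+\gamma_d\,(\rho(K)-1)+\frac1{d+1}\sum_v\delta_v$.
\end{lemma}

\begin{proof}
Summing the definition of $\delta_v$ over all vertices gives
\[
(d+1)f_d=\sum_v\delta_v+2(d-1)f_1-(d+1)(d-2)f_0 .
\]
Substitute $f_1=(d+1)f_0+\binom{d+2}2(\rho-1)$ and divide by $d+1$.
\end{proof}

\begin{corollary}\label{cor:morse}
A $d$-manifold with $d\ge3$ and at most $N$ facets has $r(M)\le 1+N/\gamma_d$.
\end{corollary}

\subsection{Rebuilding a manifold from its links}

In this section we show that, once the links are given, each critical edge costs a factor of order $N$ (\textbf{Theorem~\ref{thm:upper}}). We first isolate the counting argument, since it is needed twice.

A \emph{piece} is a finite structure with a non-empty distinguished set of \emph{ports}. A family of pieces has \emph{exponent} $s\ge0$ if, for some $C\ge1$ and all $p$, it contains at most $C^pp^{sp}$ isomorphism types with $p$ ports. An \emph{assembly} consists of finitely many pieces and a set of disjoint pairs of ports, called \emph{joints}, that make the pieces into a connected multigraph. Its \emph{excess} is the number of joints, minus the number of pieces, plus one.

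\begin{lemma}\label{lem:assembly}
For a family of exponent $s$, there are at most $(6eC)^P\,P^{sP+r}$ isomorphism types of assemblies with at most $P$ ports and excess at most $r$.
\end{lemma}

\begin{proof}
For each type of piece fix a representative with numbered ports, and identify every piece with its representative. Choose a rooted spanning tree of the assembly. List the pieces in breadth-first order, taking the children of a piece in the order of the ports at which they are attached. This numbers all the ports. We record the following data.
\begin{compactitem}[---]
\item The numbers of ports of the successive pieces: at most $2^P$ choices.
\item The types of the pieces: at most $C^PP^{sP}$ choices.
\item For each port, whether it is the parent end of a tree joint, the child end of one, or neither: at most $3^P$ choices. This determines the tree joints, because the $k$-th parent end is joined to the unique child end in the $(k+1)$-st piece.
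\item The set of remaining joints: at most $\sum_{j\le r}P^{2j}/j!\le P^re^P$ choices.
\end{compactitem}
These data determine the assembly.
\end{proof}

We say that a family $\mathcal L$ of $(d-1)$-complexes has \emph{exponent} $s$ if it has at most $C^mm^{sm}$ members with $m$ facets, for some $C$ and all $m$.

\begin{thm}\label{thm:upper}
Let $d\ge3$, let $\mathcal L$ have exponent $s$, and put $c=(d+1)(d+1)!$. There is a constant $C$, depending on $d$ and $\mathcal L$, with the following property. For all $N$ and $r$, there are at most $C^NN^{r+csN}$ \,$d$-manifolds $M$ with at most $N$ facets, all vertex links in $\mathcal L$, and $r(M)\le r$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:morse} we may assume $r\le1+N/\gamma_d$.

Take disjoint copies $S_v$ of the closed vertex stars of $M$, each with its apex marked. For a facet $F$ containing $v$, let $F_v$ be its copy in $S_v$. For an edge $uv$, let $\varphi_{uv}$ be the natural isomorphism from the star of $uv$ in $S_u$ to the star of $uv$ in $S_v$. Then $M$ is the quotient of $\bigsqcup_v S_v$ by all the maps $\varphi_{uv}$. We make two observations.

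\smallskip
(1) \emph{The map $\varphi_{uv}$ is determined by its restriction $F_u\to F_v$ to a single facet.} The restriction tells us which edges of $S_u$ and $S_v$ correspond to $uv$: they join each apex to the vertex matched with the other apex. The facets containing $uv$ are connected through ridges containing $uv$. Each such ridge lies in exactly two facets of $S_u$ and in exactly two facets of $S_v$. So the restriction has at most one extension.

\smallskip
(2) \emph{If $uvw$ is a triangle, then $\varphi_{vu}$ and $\varphi_{vw}$ determine $\varphi_{uw}$.} A facet $F_v$ lies in the domains of both maps exactly when $F$ contains $u$, $v$ and $w$. In that case $\varphi_{uw}=\varphi_{vw}\circ\varphi_{vu}^{-1}$ on $F_u$, and (1) applies.

\smallskip
Regard each $S_v$ as a piece whose ports are its facets with ordered vertices. There are at most $cN$ ports in total, and these pieces have exponent $s$. Let $A$ be a smallest percolating set. For each $uv\in A$ choose an ordered facet of $M$ whose first two vertices are $u$ and $v$, and join its copies in $S_u$ and $S_v$. Different edges use different ports, so we obtain an assembly of excess $r(M)$.

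By (1) this assembly determines the maps $\varphi_{uv}$ with $uv\in A$. By (2) it then determines all the others, and hence $M$. Now apply Lemma~\ref{lem:assembly} with $P=cN$.
\end{proof}

\subsection{Many stacked manifolds}

In this section we construct enough manifolds to match the upper bound (\textbf{Theorem~\ref{thm:lower}}).

Let $I=\{1,\dots,d+2\}$. Let $\Gamma$ be a finite connected graph whose edges are properly coloured by $I$; it need not be regular. Call $\Gamma$ \emph{admissible} if
\begin{quote}
no cycle of $\Gamma$ can be divided into two arcs each of which misses some colour.
\end{quote}
In particular, $\Gamma-i$ is then a forest for every colour $i$. Take an $I$-coloured $(d+1)$-simplex for each node of $\Gamma$. For each edge of colour $i$, glue the two simplices along the facets opposite to $i$, preserving colours. Call the result $\Omega(\Gamma)$, and put $M(\Gamma)=\partial\Omega(\Gamma)$.

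\begin{lemma}\label{lem:stacked}
Let $d\ge3$ and let $\Gamma$ be admissible, with $T$ nodes and $E$ edges. Then $M(\Gamma)$ is a $d$-manifold with $(d+2)T-2E$ facets, and its vertex links are stacked spheres. Moreover, $M(\Gamma)$ determines $\Gamma$ up to a permutation of the colours.
\end{lemma}

\begin{proof}
The faces of $\Omega=\Omega(\Gamma)$ with colour set $J$ correspond to the components of $\Gamma-J$. Suppose that the simplices of two nodes share their vertex of colour $i$ for every $i\in J$. Then for each $i\in J$ the nodes are joined by a path $P_i$ that avoids $i$. If $P_i\ne P_j$, then a subpath of $P_i$ and a subpath of $P_j$ form a cycle, contrary to admissibility. So all the $P_i$ coincide, and the two nodes lie in the same component of $\Gamma-J$. Hence faces are determined by their vertices, and $\Omega$ is a simplicial complex.

A vertex of colour $i$ corresponds to a tree of the forest $\Gamma-i$, and its link is the corresponding tree of $d$-simplices. So $\Omega$ is a PL manifold with boundary, and the vertex links of $M(\Gamma)$ are stacked spheres. All vertices and edges of $\Omega$ lie on the boundary, so $M(\Gamma)$ is connected. The facet count is immediate.

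Each vertex link of $\Omega$ is determined by its boundary. Hence $M(\Gamma)$ determines $\Omega$, whose dual graph is $\Gamma$. The colouring is determined by the colouring of one simplex.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $\Gamma$ is admissible, then $M(\Gamma)$ is a smooth triangulation of a smooth manifold.
\end{lemma}

\begin{proof}
We give $\Omega$ a projective structure with locally convex boundary. We then smooth the boundary along a transverse field, in the manner of Cairns and Whitehead \cite{WhTr}.

\smallskip\noindent\emph{Charts.}
Let $W=\langle s_i\ (i\in I)\mid s_i^2=1\rangle$. Its Cayley graph is an $I$-coloured tree. Let $W$ act on $\RR^I$ by the Tits representation, with fundamental chamber $Q=\{x: x_i\ge0\text{ for all }i\}$. We use two standard facts \cite[\S5.13]{Humphreys}.
\begin{compactenum}[(a)]
\item For an edge $\{w,ws_i\}$ of the Cayley tree, the hyperplane $w\{x_i=0\}$ has the chambers of the two components of the complement of that edge on its two opposite closed sides.
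\item If $x$ and $wx$ both lie in $Q$, then $wx=x$, and $w$ lies in the subgroup generated by those $s_i$ for which $x_i=0$.
\end{compactenum}
The star of a vertex of $\Omega$ corresponds to a subtree of $\Gamma$. This subtree embeds in the Cayley tree as a coloured subtree $\mathcal T$, uniquely up to the action of $W$. Map the simplex of $w\in\mathcal T$ projectively onto the set of rays of $wQ$, sending its vertex of colour $j$ to the ray of $we_j$. By (b), this embeds the star in the sphere of rays $S^{d+1}$.

The image is convex. Indeed, let $K=\bigcup_{w\in\mathcal T}wQ$, and let $P$ be the intersection of the half-spaces given by (a) for the edges that leave $\mathcal T$. Then $K\subseteq P$. Outside finitely many cones of codimension two, $\partial K$ is contained in $\partial P$. The interior of $P$ stays connected when these cones are removed, so $K=P$.

The open stars of two adjacent vertices overlap in the open star of an edge, where the two charts differ by a single element of $W$. We thus have a smooth atlas on $\Omega$ in which, near each boundary point, $\Omega$ is a convex polyhedron.

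\smallskip\noindent\emph{Smoothing.}
Call a vector at a point of $M=M(\Gamma)$ \emph{inward} if it lies in the interior of the tangent cone of $\Omega$. The inward vectors at a point form a convex set. In an affine chart, a constant field that is inward at one point is inward at all nearby boundary points. A partition of unity therefore gives a smooth vector field $\xi$ on $\Omega$ that is inward along $M$.

Its flow $\psi_\tau$ exists for all $\tau\ge0$, and orbits starting on $M$ never return to $M$. So $(x,\tau)\mapsto\psi_\tau(x)$ is injective on $M\times[0,\infty)$. By invariance of domain it maps $M\times(0,\infty)$ homeomorphically onto an open subset $U$ of the interior of $\Omega$.

The space $X$ of orbits in $U$ is homeomorphic to $M$. Small discs transverse to $\xi$ give charts on $X$, and their transition maps are smooth. The homeomorphism $t:M\to X$ that sends $x$ to the orbit of $\psi_1(x)$ is smooth on each simplex. Up to a linear isomorphism, its differential at $x$ is the projection along $\xi(x)$ of the boundary of the tangent cone of $\Omega$. This projection is injective, because the cone is convex and $\xi(x)$ lies in its interior.
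\end{proof}

\begin{thm}\label{thm:lower}
For $d\ge3$ there are at least $N^{N/\gamma_d}e^{-O(N)}$ non-isomorphic manifolds $M(\Gamma)$ with $\Gamma$ admissible and with at most $N$ facets.
\end{thm}

\begin{proof}
Let $k$ be large and put $\ell=\lfloor k^{1/5}\rfloor$. Given permutations $\pi_1,\pi_2,\pi_3$ of $\{1,\dots,k\}$, let $H$ be the cubic multigraph with nodes $x_1,\dots,x_k,y_1,\dots,y_k$ and with an edge $x_ay_{\pi_j(a)}$ of \emph{type} $j$ for all $a$ and $j$. Call a cycle \emph{bad} if it can be divided into at most four arcs, each using at most two types.

\smallskip\noindent\emph{Step 1: few short bad cycles.}
An arc with at most two types alternates between them. So only $O(\ell^4)$ words in the types describe bad cycles of length at most $4\ell$. Choose the permutations independently and uniformly at random. The expected number of cycles following a given word of length $m\le4\ell$ is at most $2k^m(k-m)^{-m}\le3$. The probability that $H$ is disconnected is at most $\sum_{1\le j\le k/2}\binom kj^{-1}=O(1/k)$.

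By Markov's inequality, for at least $k!^3/2$ triples the graph $H$ is connected and has $O(k^{4/5})$ bad cycles of length at most $4\ell$. We consider only these triples.

\smallskip\noindent\emph{Step 2: removing all bad cycles.}
Delete one edge from each bad cycle of length at most $4\ell$. Also cut each two-type cycle of length greater than $\ell$ into arcs of length at most $\ell$. This deletes $O(k^{4/5}+k/\ell)=O(k^{4/5})$ edges.

In the remaining graph, every arc with at most two types has length at most $\ell$. A bad cycle would therefore have length at most $4\ell$, so none is left. Now put back a minimal set of deleted edges that makes the graph connected. This creates no cycles. The result is a connected spanning subgraph $H'$ of $H$ without bad cycles, in which the number of edges of type $j$ is $k_j=k-O(k^{4/5})$.

\smallskip\noindent\emph{Step 3: subdividing.}
Fix a partition of $I$ into three non-empty sets $I_1,I_2,I_3$. Replace each type $j$ edge of $H'$ by a path of $|I_j|$ edges that carries the colours of $I_j$ in increasing order. Call the resulting properly coloured graph $\Gamma$.

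Suppose a cycle of $\Gamma$ is divided into two arcs, each missing a colour. At most two edges of $H'$ contain a division point in their interior. The other edges of the corresponding cycle of $H'$ form at most two arcs, each missing a type. That cycle is bad, a contradiction. So $\Gamma$ is admissible.

The graph $\Gamma$ has $T=2k+\sum_jk_j(|I_j|-1)$ nodes and $E=\sum_jk_j|I_j|$ edges. If every $k_j$ were equal to $k$, these numbers would be $(d+1)k$ and $(d+2)k$. By Lemma~\ref{lem:stacked}, the number of facets of $M(\Gamma)$ is
\[
(d+2)(d+1)k-2(d+2)k+O(k^{4/5})=\gamma_dk+O(k^{4/5}).
\]

\noindent\emph{Step 4: counting.}
By Lemma~\ref{lem:stacked}, $M(\Gamma)$ determines $\Gamma$ up to $(d+2)!$ choices. To recover the triple it suffices to mark the nodes of the forms $x_a$ and $y_a$ (at most $3^T$ choices), to number them ($k!^2$ choices), and to list the $O(k^{4/5})$ missing edges ($e^{o(k)}$ choices). So we obtain at least $k!\,e^{-O(k)}$ different manifolds. Taking $k=N/\gamma_d-O(N^{4/5})$ proves the claim.
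\end{proof}

\subsection{Asymptotic enumeration}

\begin{thm}\label{thm:count}
Let $d\ge3$. Each of the following classes has $N^{N/\gamma_d}e^{O(N)}$ members with at most $N$ facets:
\begin{compactenum}[\rm(1)]
\item the smooth triangulations of closed connected $d$-manifolds;
\item the $d$-manifolds with all vertex links in $\mathcal L$, where $\mathcal L$ is any family of exponent $0$ that contains the stacked spheres, such as the shellable or the LC spheres.
\end{compactenum}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:AB}, the vertex links in case (1) also lie in a family of exponent $0$. The upper bounds follow from Theorem~\ref{thm:upper} and Corollary~\ref{cor:morse}. The lower bounds follow from Theorem~\ref{thm:lower} and Lemmas~\ref{lem:stacked} and~\ref{lem:smooth}.
\end{proof}

\section{Applications}

\subsection{The topology of a random triangulation}

In this section we show that in a typical smooth triangulation almost all critical edges are accounted for by homology (\textbf{Theorem~\ref{thm:typical}}). The following lemma is a Mayer--Vietoris argument for infinitesimal motions, in the spirit of Kalai \cite{Kalai} and of the partition complex \cite{AY}.

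\begin{lemma}\label{lem:rigid}
If $M$ is a $d$-manifold with $d\ge4$, then
$g_2(M)\le\binom{d+2}2\,b_1(M)+\sum_v\delta_v$.
\end{lemma}

\begin{proof}
Place the vertices generically in $\RR^{d+1}$. For a subcomplex $K$, let $R_K$ be the rigidity map, which sends velocities of the vertices to first-order changes of the squared edge lengths. Let $V$ be the space of infinitesimal isometries of $\RR^{d+1}$; it has dimension $\binom{d+2}2$.

Coning turns generic rigidity in $\RR^e$ into generic rigidity in $\RR^{e+1}$ (see \cite{Kalai}). Edge links have dimension $d-2\ge2$. So by Theorem~\ref{thm:LBT}, the kernel of $R_K$ is $V$ whenever $K$ is $M$, a vertex star or an edge star. Counting dimensions, the cokernel of $R_M$ has dimension $g_2(M)$, and the cokernel of $R_{\st v}$ has dimension $g_2(\link v)$.

Let $Z$ be the space of functions on the edges of $M$ whose restriction to every $\st v$ lies in the image of $R_{\st v}$. Its codimension is at most $\sum_vg_2(\link v)$. For $z\in Z$ choose velocities $m_v$ on $\st v$ that induce $z$ there and depend linearly on $z$. On the star of an edge $uv$, the difference $m_u-m_v$ is given by a unique $\theta_{uv}\in V$. For a triangle $uvw$, the sum $\theta_{uv}+\theta_{vw}+\theta_{wu}$ vanishes at the vertices of a facet. These span an affine hyperplane, so the sum is zero. Thus $z\mapsto[\theta]$ is a linear map $Z\to H^1(M;V)$.

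If $[\theta]=0$, we can change each $m_v$ by an element of $V$ so that $m_u=m_v$ on the star of every edge $uv$. Then the velocities $v\mapsto m_v(v)$ induce $z$, so $z$ lies in the image of $R_M$. It follows that
\[
g_2(M)\le\tbinom{d+2}2\,b_1(M)+\sum_vg_2(\link v).
\]
Finally, Lemma~\ref{lem:facets} applied to $\link v$, which has dimension $d-1\ge3$, gives
$\delta_v\ge\frac{2(d-2)}d\,g_2(\link v)$. As $g_2(\link v)\ge0$ and $d\ge4$, we get $\delta_v\ge g_2(\link v)$.
\end{proof}

\begin{thm}\label{thm:typical}
Let $d\ge4$ and let $N$ be large. Among the smooth triangulations of closed connected $d$-manifolds with at most $N$ facets, all but a fraction $e^{-N}$ satisfy
\[
f_0=O(N/\log N)\qquad\text{and}\qquad b_1=N/\gamma_d+O(N/\log N).
\]
\end{thm}

\begin{proof}
By Theorems~\ref{thm:AB} and~\ref{thm:upper}, at most $C^Ne^{-KN}N^{N/\gamma_d}$ of them have $r(M)\le N/\gamma_d-KN/\log N$. By Theorem~\ref{thm:count}, this is at most a fraction $e^{-N}$ of the total if the constant $K$ is large enough.

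For all the others, $\rho(M)>N/\gamma_d-KN/\log N$ by Lemma~\ref{lem:rrho}. Lemma~\ref{lem:facets} then shows that $f_0$ and $\sum_v\delta_v$ are $O(N/\log N)$. Lemma~\ref{lem:rigid} gives $b_1\ge\rho(M)-O(N/\log N)$, while $b_1\le r(M)\le1+N/\gamma_d$.
\end{proof}

\subsection{Triangulations of a fixed manifold}

\begin{thm}\label{thm:fixed}
Let $X$ be a closed connected smooth manifold of dimension $d\ge3$. There is a constant $C$ such that $X$ has at most $C^NN^{2N/((d-2)(d+1)(d+2))}$ smooth triangulations with at most $N$ facets.
\end{thm}

\begin{proof}
Let $M$ be such a triangulation; implied constants may depend on $X$. By Theorem~\ref{thm:g}, we have $h''_j\ge h''_2$ for the $d-2$ indices $j=2,\dots,d-1$, and $h''_j\ge0$ for the other indices. Since $h_2\ge g_2$,
\[
N\ \ge\ \sum_jh_j\ \ge\ (d-2)\,h''_2-O(1)\ \ge\ (d-2)\,g_2(M)-O(1).
\]
By Lemma~\ref{lem:rrho},
\[
r(M)\ \le\ \rho(M)\ \le\ \frac{2N}{(d-2)(d+1)(d+2)}+O(1).
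\]
Theorems~\ref{thm:AB} and~\ref{thm:upper} complete the proof.
\end{proof}

For $d\ge4$ this exponent is strictly smaller than $1/\gamma_d$. So the smooth triangulations of any given manifold form a superexponentially small fraction of all smooth triangulations.

\subsection{Arbitrary triangulations and Gromov's question}

In this section we drop smoothness. Let $s_d(N)$ and $t_d(N)$ be the numbers of $d$-manifolds with at most $N$ facets that are, respectively, homeomorphic to $S^d$ and arbitrary. Put
\[
\sigma_d=\limsup_{N\to\infty}\frac{\log s_d(N)}{N\log N},\qquad
\lambda_d=\limsup_{N\to\infty}\frac{\log t_d(N)}{N\log N}.
\]

\begin{thm}\label{thm:equiv}
The following are equivalent:
\begin{compactenum}[\rm(a)]
\item $\sigma_d=0$ for all $d$;
\item $t_d(N)=N^{N/\gamma_d+o(N)}$ for all $d\ge3$;
\item $\liminf_{d\to\infty}d\lambda_d=0$;
\item $\alpha_d=\frac1{2d}$ for all $d\ge3$;
\item $\alpha_d\to0$.
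\end{compactenum}
\end{thm}

\begin{proof}
The implications (b)$\Rightarrow$(c) and (d)$\Rightarrow$(e) are clear.

\smallskip\noindent(a)$\Rightarrow$(b).
Let $L$ be a vertex link of a $d$-manifold. Its suspension is covered by two copies of the open star, so it is a manifold. It is simply connected and has the homology of $S^d$, so it is a sphere by the Poincar\'e conjecture. It has twice as many facets as $L$, and it contains $L$ as a vertex link.

Hence (a) implies that the family of all vertex links of $d$-manifolds has exponent $s$ for every $s>0$. Now use Theorem~\ref{thm:upper} and Corollary~\ref{cor:morse} for the upper bound, and Theorem~\ref{thm:lower} for the lower bound.

\smallskip\noindent(c)$\Rightarrow$(a).
Let $d>e\ge1$ and let $S$ be an $e$-sphere with $N$ facets. Its join with the boundary of a $(d-e)$-simplex is a $d$-sphere with $(d-e+1)N$ facets, in which $S$ is the link of one of $O(N)$ faces. So $\lambda_d\ge\sigma_e/(d-e+1)$, and therefore $d\lambda_d\ge\sigma_e$.

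\smallskip\noindent(e)$\Rightarrow$(a).
Colour the vertices of the barycentric subdivision of an $e$-sphere $S$ by dimension. This gives an $(e+1)$-coloured graph with $(e+1)!\,f_e(S)$ nodes, which determines $S$.

Now add a new colour $*$ whose edges are parallel to those of colour $1$. As is well known, this suspends $X(G)$. To see it, use on each simplex the coordinates $\tau=x_1-x_*$, $\;y_1=2\min(x_1,x_*)$, and $y_j=x_j$ for the other colours. Then $\sum y_j=1-|\tau|$, and the facets $x_1=0$ and $x_*=0$ together form the set $y_1=0$.

The number of nodes does not change under this operation. Repeating it gives $\alpha_d\ge\sigma_e/(e+1)!$ for all $d\ge e$.

\smallskip\noindent(a)$\Rightarrow$(d).
The bound $\alpha_d\ge\frac1{2d}$ is proved in \cite{CP}. For the converse, let $G$ be a connected $(d+1)$-coloured graph with $N$ nodes such that $X(G)$ is a manifold.

The components of $G-i$ describe the links of the vertices of colour $i$. The barycentric subdivision of such a link is a vertex link in a simplicial $d$-manifold. It determines the component once each of its vertices is labelled by a set of colours, which leaves only exponentially many choices. So, as in the proof of (a)$\Rightarrow$(b), these components have exponent $s$ for every $s>0$ when regarded as pieces with their nodes as ports.

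Let $n_i$ and $n_{ij}$ be the numbers of components of $G-i$ and of $G-\{i,j\}$. Fix colours $i\ne j$, and take as pieces the components of $G-i$ and of $G-j$. For each component of $G-\{i,j\}$, choose one node and join its two copies. Since $G$ is connected, this is an assembly. It has $2N$ ports and excess
\[
r_{ij}=n_{ij}-n_i-n_j+1 .
\]
It determines $G$, because an isomorphism of connected coloured graphs is determined by the image of one node. By Lemma~\ref{lem:assembly}, it remains to find a pair of colours with $r_{ij}\le1+\frac N{2d}$.

The link of a vertex of $X(G)$ is a Gorenstein$^*$ simplicial poset of dimension $d-1$. Its $h$-vector $(h_0,\dots,h_d)$ is therefore non-negative and symmetric \cite{Stanley}. If the link has $m$ facets and $m_0$ vertices, then $m\ge2+2h_1=2+2(m_0-d)$, because $d\ge3$. Write $f_0=\sum n_i$ and $f_1=\sum_{i<j}n_{ij}$. Summing over the vertices of $X(G)$ gives
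\[
(d+1)N\ \ge\ 4f_1-2(d-1)f_0\ \ge\ 4(f_1-df_0)\ =\ 4\sum_{i<j}(r_{ij}-1).
\]
There are $\binom{d+1}2$ pairs of colours, so one of them has $r_{ij}-1\le\frac N{2d}$.
\end{proof}

\begin{corollary}
Either $\lambda_d=\frac1{(d-1)(d+2)}$ for all $d\ge3$, or there is a constant $c>0$ such that $\lambda_d\ge c/d$ for all large $d$.
\end{corollary}

\begin{remark}
The proof of (a)$\Rightarrow$(b) works one dimension at a time. If $d$-spheres are exponentially many, then $t_d(N)=N^{N/\gamma_d}e^{O(N)}$. For PL manifolds it is enough to assume this for PL $(d-1)$-spheres, by Theorem~\ref{thm:count}(2).
\end{remark}

\end{document}
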